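\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vs}{\varsigma}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfC}{\mathsf C}
\newcommand{\A}{\mathcal A}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Fractal spheres in analytic sub-Riemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct polynomial sub-Riemannian structures on $\R^n$ having spheres of Euclidean Hausdorff dimension arbitrarily close to $n$. This dimension is carried by points that are reached only by strictly abnormal length minimizers. Thus, even in the analytic category, the end-points of abnormal minimizers need not lie in countably many hypersurfaces. The examples are homogeneous spaces of free nilpotent Lie groups.
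\end{abstract}

\maketitle

\section{Introduction}

Consider a bracket generating distribution with a metric on an $n$-dimensional manifold, and assume that the resulting Carnot-Carath\'eodory distance $d$ is complete. Every length minimizer is a normal or an abnormal extremal. It is \emph{strictly abnormal} if it is not normal. Given a point $o$, let $\mathrm{Abn}^{\min}(o)$ be the set of end-points of the abnormal minimizers starting from $o$.

Two central questions of the subject concern the size of $\mathrm{Abn}^{\min}(o)$ and the regularity of the spheres centered at $o$, see \cite[Chapter 10]{Mont} and \cite{Aopen}. The set $\mathrm{Abn}^{\min}(o)$ is closed and nowhere dense \cite{RT,Asmooth}, and the minimizing Sard conjecture asks whether it is negligible, see \cite{Rif}. For analytic structures, the known results point to much more. Le Donne, Leonardi, Monti and Vittone \cite{LLMV} showed that each abnormal curve of a free nilpotent group lies in an explicit algebraic variety, and asked what survives of this in analytic manifolds. The union of all abnormal curves from a point has dimension at most $1$ in analytic $3$-manifolds \cite{BFPR}, and it has codimension at least $3$ in several classes of groups \cite{LMOPV,LLNPR}. For nilpotent groups, a conjecture places it in a proper algebraic subvariety \cite[Conjecture 10.6.1]{LD}. The recent counterexamples to the Sard conjecture \cite{LRT,WZ} are not analytic, and they concern curves that are not required to minimize.

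The situation for spheres is similar. Analytic spheres are subanalytic in the absence of abnormal minimizers, and can fail to be so in their presence \cite{AS,ABCK}. Breuillard and Le Donne conjectured that spheres in Carnot groups are rectifiable in the Euclidean sense, and in particular are not fractal \cite[Conjecture 9.1]{BLD}. Positive results are in \cite{LNG,LN}.

We show that no theorem of this kind holds for analytic manifolds, not even for the homogeneous spaces of free nilpotent groups. The symbol $\dim_H$ stands for the Euclidean Hausdorff dimension.

\begin{teo}\label{main}
There is an integer $r_0$ with the following property. For every $\ep>0$ there exist $n$, a point $o\in\R^n$, an open interval $\mathcal I\subset(0,\infty)$, and $r_0$ polynomial vector fields on $\R^n$ such that:
\begin{itemize}
\item[i)] the vector fields are linearly independent and bracket generating at every point, they generate a nilpotent Lie algebra, and the distance $d$ obtained by declaring them orthonormal is complete;
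\item[ii)] for every $\varrho\in\mathcal I$, the sphere $\{d(o,\cdot)=\varrho\}$ contains a set $\Sigma_\varrho$ with
\[
\dim_H\Sigma_\varrho>n-\ep;
\]
\item[iii)] every length minimizer from $o$ to a point of $\Sigma_\varrho$ is strictly abnormal.
\end{itemize}
In particular, $\dim_H\mathrm{Abn}^{\min}(o)>n-\ep$.
\end{teo}

For $\ep<1$, neither these spheres nor $\mathrm{Abn}^{\min}(o)$ can be covered by countably many Lipschitz hypersurfaces. The bound in ii) cannot be replaced by $\dim_H\Sigma_\varrho=n$, see Remark \ref{sharp}. In the setting of \cite{LLMV}, the theorem has the following consequence.

\begin{corol}\label{carnot}
For every $\ep>0$ there are a free Carnot group $\mathbb F$ of rank $r_0$, a closed connected subgroup $\mathbb H$, and an open interval of radii $\varrho$ for which the set of points at distance $\varrho$ from $\mathbb H$ has Euclidean Hausdorff dimension larger than $\dim\mathbb F-\ep$.
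\end{corol}

Let us describe the construction. The minimizers consist of three arcs. On the first arc, a system of quadratic equations forces the curve through infinitely many stages, in each of which it chooses finitely many bits. The bits are written in a stratified group $G$, where they form a Cantor set of almost full dimension. They also change the length by a tiny amount, and this makes the sphere rough. The other two arcs fill an open set in the remaining coordinates, without forming corners.

The main difficulty is that a competitor must not be able to change the value written in $G$ at a small cost. We need a perturbation of size $\delta$ to move this value only by $O(\delta^m)$, with $m$ large. In the $C^\infty$ category one would prescribe the values with bump functions. With polynomials, the scale of a stage is a continuous variable and is itself perturbed. We replace it by a function of a \emph{winding number}, which is insensitive to perturbations, and we read this integer to order $m$ through iterated integrals. This is Proposition \ref{flat}, the main technical result of the paper.

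Some ingredients are borrowed. Infinite binary choice as a source of critical values is due to Kupka \cite{Kupka}, and it was realized for smooth end-point maps in \cite{LRT}. The use of an integral of squares to prove minimality, with the estimate in Step 2 of Section \ref{MIN}, goes back to Liu and Sussmann \cite{LS}. Nonsmooth and branching minimizers in analytic structures were found in \cite{CJ,RSS}. The Cantor set is related in spirit to Balogh's sets of tangency \cite{Balogh}.

Our structures are not left invariant structures on groups. Hence the conjectures of \cite{BLD} and \cite{LD}, as stated there, are not decided here. Nor do we claim that $\mathrm{Abn}^{\min}(o)$ has positive measure. It would be interesting to know whether $\mathbb H$ can be trivial in Corollary \ref{carnot}, and whether arbitrarily small spheres can be fractal.

\section{Triangular structures and length of curves}

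We call \emph{triangular structure} a distribution on $\R^{1+c}_x\times\R^{n-1-c}_z$ defined by equations $dz_j=\theta_j$, where $\theta_j$ is a combination of $dx_0,\dots,dx_c$ whose coefficients are polynomials in $x,z_1,\dots,z_{j-1}$. The horizontal lifts $X_0,\dots,X_c$ of the coordinate vector fields of $\R^{1+c}$ are declared orthonormal. So the length of a horizontal curve is the Euclidean length of its projection. Horizontal curves of bounded length starting in a bounded set stay in a bounded set.

\begin{lemma}\label{orbit}
The vector fields $X_0,\dots,X_c$ generate a nilpotent Lie algebra and define an action of a free Carnot group $\mathbb F$ of rank $1+c$ on $\R^n$. If the points joined to some $o$ by horizontal curves form a set of Hausdorff dimension larger than $n-1$, then the action is transitive, the distribution is bracket generating, and the distance is complete.
\end{lemma}

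\begin{proof}
Give weight $1$ to each $x_i$, and give $z_j$ a weight larger than the weighted degree of the coefficients of $\theta_j$. Then each $X_i$ lowers the weighted degree of polynomials. This proves nilpotency, and shows that $\mathbb F$ acts by unipotent maps on the space of polynomials of degree at most a given number. Evaluation embeds $\R^n$ equivariantly in the dual of such a space. Orbits of unipotent linear actions of connected groups are closed, by the Chevalley--Rosenlicht theorem \cite[Theorem 3.1.4]{CG}. The orbit of $o$ is also a submanifold of dimension larger than $n-1$, so it is open. Hence it is $\R^n$, and the Lie algebra spans every tangent space. Balls are bounded, so the distance is complete.
\end{proof}

\begin{lemma}\label{calib}
Let $p_*$ be a $C^2$ map from an interval to $\R^c$, with $|\dot p_*|\le 1/2$ and $|\ddot p_*|\le1$, and let $T(t)$ be the unit tangent to its graph. Let $\hat\gamma(s)=(t(s),p(s))$, $s\in[0,\ell]$, be a $1$-Lipschitz curve with end-points on the graph and $t(0)<t(\ell)$. Assume that $\ell$ is at most the length $\ell_*$ of the graph between these points. Set
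\[
\Delta=p-p_*(t),\qquad E=\int_0^\ell\big(1-\langle T(t),\hat\gamma'\rangle\big)\,ds .
\]
Then, with constants depending only on $c$,
\begin{gather}
\int_0^\ell\big(|\hat\gamma'-T|^2+|\Delta'|^2+(t')^-\big)\,ds\lesssim E,\label{energy}\\
E\lesssim\sum_i\int_0^\ell\big(|\dot p_{*i}(t)|+|\ddot p_{*i}(t)|\big)\,|\Delta_i|\,ds.\label{gain}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\hat\gamma'-T|^2\le2(1-\langle T,\hat\gamma'\rangle)$, $|\Delta'|\lesssim|\hat\gamma'-T|$ and $(t')^-\lesssim|\hat\gamma'-T|^2$. This gives \eqref{energy}. Write $\hat\gamma=(t,p_*(t))+(0,\Delta)$ and integrate by parts:
\[
\int_0^\ell\langle T,\hat\gamma'\rangle\,ds=\ell_*-\int_0^\ell\langle\dot T(t),(0,\Delta)\rangle\,t'\,ds.
\]
As $\ell\le\ell_*$ and $|\dot T_i|\lesssim|\dot p_{*i}|+|\ddot p_{*i}|$, we obtain \eqref{gain}.
\end{proof}

We shall also use an elementary fact. If a Lipschitz function $f$ on a compact interval vanishes at some point, then
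\begin{equation}\label{spike}
\sup|f|^{q+1}\lesssim\mathrm{Lip}(f)\int|f|^q,\qquad q\ge1.
\end{equation}

\section{A system of quadratic equations}\label{MACH}

We fix $M=1000$. The construction in this section depends on an integer $L\ge1$ and on a number $\lambda\in(1,2)$. By \cite{Pol}, for every sequence of positive numbers $t_k$ with $t_{k+1}/t_k\ge\lambda$ there is a positive number whose products with all the $t_k$ stay at positive distance from $\Z$. We apply this to $t_k=2\lambda^k$ and multiply by a power of $\lambda$. This gives $\mu\ge2$ such that
\begin{equation}\label{dioph}
\inf_{k\ge0}|\cos(\pi\mu\lambda^k)|>0.
\end{equation}
Let $n_k$ be the integer nearest to $\mu\lambda^k$.

\subsection{The model functions}
For $t\in[-1,0)$ set $\ph(t)=\omega\log(1/|t|)$, where $\omega=2\pi/\log\lambda$. \emph{Stage $k$} is the interval where $\ph\in[2\pi k,2\pi(k+1)]$. On it, $|t|\asymp\lambda^{-k}$. Let
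\[
h_0=\sin^M(5L\ph),\qquad h_j=\big(\cos\ph-\cos(j\pi/5)\big)^{M+1},\quad j=1,\dots,4,
\]
and let $h_j^\pm\ge0$ be the positive and negative parts. The zeros of $h_0$ divide the interval $(4\pi/5,6\pi/5)$, where $h_4<0$, into intervals $I_1,\dots,I_{2L}$. The sets $2\pi k+I_j$ are called \emph{writing intervals}.

Define $\rho$ and $\theta$ by $\rho(-1)=1$, $\theta(-1)=0$ and
\[
t^2\dot\rho=|t|(M-\omega_1h_1^+)\rho,\qquad t^2\dot\theta=h_2^-h_3^+(\omega_2+\omega_3\sin\ph).
\]
The constant $\omega_1$ is chosen so that $\rho$ is $2\pi$-periodic in $\ph$. Notice that
\begin{equation}\label{rconst}
\frac{d}{dt}(t^M\rho)=-\omega_1|t|^{M-1}\rho\,h_1^+ .
\end{equation}
The constants $\omega_2,\omega_3$ are chosen so that $\theta$ increases by $2\pi\mu$ for $\ph\in[2\pi/5,3\pi/5]$ and decreases by $2\pi\mu$ for $\ph\in[7\pi/5,8\pi/5]$. This is possible because $\sin\ph$ has opposite signs on the two intervals. By scaling, in stage $k$ we have $\theta=0$ where $h_2\ge0$, and $\theta=2\pi\mu\lambda^k$ where $h_3\le0$.

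Choose polynomials $S_3,S_4$ in $\cos\ph$ with $S_3h_3^2+S_4h_4^2=1$, and let
\[
\chi_0=S_3(h_3^-)^2+S_4(h_4^-)^2,\qquad \Xi=(1-\chi_0)e^{i\theta}+\chi_0 .
\]
Then $\chi_0=0$ where $h_3\ge0$, and $\chi_0=1$ where $h_4\le0$. We have
\[
\Xi=e^{i\theta/2}\big(\cos(\theta/2)+i(1-2\chi_0)\sin(\theta/2)\big).
\]
By \eqref{dioph}, $\Xi$ is bounded away from $0$. Its continuous logarithm with $\log\Xi(-1)=0$ satisfies $|\arg\Xi-\theta|<\pi$, and in stage $k$
\begin{equation}\label{winding}
\log\Xi=0\ \text{ where }h_2\ge0,\qquad \log\Xi=2\pi i\,n_k\ \text{ where }h_4\le0.
\end{equation}
Finally, set $\nu=|t|\arg\Xi/2\pi$ and $\iota=(\nu^2+(1-\chi_0)^2)^{-M/2}$. Since $\nu\asymp1$ where $\chi_0\ne0$, we have $\iota\asymp1$. Moreover,
\begin{equation}\label{iota}
t^M\iota=n_k^{-M}\quad\text{in stage $k$, where }h_4\le0.
\end{equation}

\subsection{The equations}
We make a finite list of bounded complex functions of $t$ that contains
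\[
e^{i\ph},\quad h_0,\quad h_j^\pm,\quad \rho,\quad \rho^{-1},\quad \rho^2,\quad \Xi,\quad \Xi^{-1},\quad \iota,\quad \iota^2 .
\]
Each entry $b$ is obtained from earlier entries by one of four rules.
\begin{itemize}
\item[(P)] $b=b'b''$, where $b',b''$ are affine functions, with coefficients in $\C[t]$, of the real and imaginary parts of earlier entries.
\item[(I)] $b=1/b'$, where $b'$ is an earlier entry bounded away from $0$.
\item[(D)] $t^2\dot b=b'b+b''$, where $b',b''$ are earlier entries and the homogeneous equation has a solution $b_0$ with $|t|\lesssim|b_0|\lesssim1$. The function $\tilde b=(b'+Mt)b+b''$ is then added to the list as well.
\item[(R)] $b=\sqrt{(b')^+}+i\sqrt{(b')^-}$, where $b'$ is one of $h_0^2,h_1,\dots,h_4$. We call $b$ a \emph{root}. A root enters later rules only through the products $(\re b)^2$ and $(\im b)^2$.
\end{itemize}
Rule (D) is needed five times, for $e^{i\ph}$, $e^{5iL\ph}$, $\rho$, $e^{i\theta}$ and $\nu$. For the last one, observe that $t^2\dot\Xi$ is a polynomial in $t,e^{\pm i\ph},e^{i\theta}$ and the $h_j^\pm$, and that $b_0=|t|$. The parameters $L,\lambda,\mu$ affect only the coefficients in the rules. Thus \emph{the length of the list is an absolute constant}. By induction along the list, entries other than roots satisfy $|\dot b|\lesssim t^{-2}$ and $|\ddot b|\lesssim t^{-4}$.

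We introduce a real coordinate $\sigma$ and a complex coordinate $y_b$ for each entry. For each use of (D) we introduce a further complex coordinate $R_b$. To the rules we associate the equations
\begin{equation}\label{eqs}
\begin{array}{ll}
&\sigma(\sigma-t^M)=0,\\
\text{(P)}&\sigma y_b=y_{b'}y_{b''},\\
\text{(I)}&y_by_{b'}=\sigma^2,\\
\text{(D)}&\sigma y_{\tilde b}=(y_{b'}+Mt\sigma)y_b+\sigma y_{b''},\qquad \sigma R_b=0,\\
\text{(R)}&y_b^2=\sigma y_{b'}.
\end{array}
\end{equation}
In (P), $y_{b'}$ and $y_{b''}$ denote the linear forms in $(\sigma,y)$ obtained by homogenizing $b'$ and $b''$. The equations are solved by $R=0$ and
\[
\sigma_*=t^M,\quad y_{*b}=t^Mb\quad\text{for }t<0,\qquad\quad \sigma_*=0,\quad y_*=0\quad\text{for }0\le t\le1 .
\]
This solution is of class $C^2$ and satisfies $t^2dy_b=y_{\tilde b}\,dt$ for each use of (D). The sign of a root can be changed at each of its zeros. We abbreviate $x=y_{e^{i\ph}}$, and write $y_\flat$ for the coordinate of the root of $h_0^2$. The signs in $y_\flat=\pm t^Mh_0$ will be the bits.

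We add a complex coordinate $\zeta$ and two real coordinates $u,p_0$, and put
\[
p=(p_0,\sigma,y,\zeta,u)\in\R^c .
\]
The number $c$ is an absolute constant, and $r_0=1+c$. The \emph{folding} $p\mapsto\hat p$ replaces each root coordinate $y_b$ by $|\re y_b|+i|\im y_b|$, and $\zeta$ by $|\zeta|$. It is $1$-Lipschitz.

\section{A Cantor set in a stratified group}\label{CANTOR}

Let $V$ be a finite dimensional space of polynomials on a Euclidean space $U$, invariant under translations and spanned by homogeneous polynomials $q_\alpha$. Then $G(V)=U\times V^*$ is a nilpotent group for the law
\[
(v,Z)(v',Z')=\big(v+v',\ q\mapsto Z(q)+Z'(q(v+\cdot))\big).
\]
Given $1$-forms $\eta=(\eta^v,\eta^0)$ with values in $U\times\R$, we say that a curve in $G(V)$ is \emph{driven by $\eta$} if $dv=\eta^v$ and $dZ(q)=q(v)\eta^0$. These equations are left invariant.

Fix an integer $N>12c+20$ and an even integer $B\ge2$. Put $m=N$ and $\Lambda=2^{B+2}$. Let $G=G_1\times G_2$, where
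\begin{itemize}
\item $G_1=G(V)$ with $U=\R^c$ and $V=\mathrm{span}\{1,v_1,\dots,v_c,|v|^2\}$;
\item $G_2=G(V)$ with $U=\R$ and $V=\mathrm{span}\{1,v,\dots,v^{N-1}\}$. This is the filiform Carnot group of step $N$.
\end{itemize}
We list the coordinates $g_1,\dots,g_D$ of $G$, where $D=2c+N+3$. We begin with $G_1$, and in each factor we put first $v$ and then the $Z(q_\alpha)$ by increasing degree. All coordinates of $G_1$ get the weight $w_i=6$. The coordinates of $G_2$ get their homogeneous degrees $w_i=1,1,2,\dots,N$.

\subsection{Digits}
In each stage we use the following bits. There are $w_iB$ bits belonging to the coordinate $g_i$, for $i<D$. There are $(N-12c-20)B$ bits belonging to $g_D$. Finally, there are $8B$ \emph{length bits}. We define $L$ so that the total number is $2L$. We attach the bits to the intervals $I_1,\dots,I_{2L}$, in such a way that those belonging to the coordinates $v$ come last.

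For $i<D$, let $A_i$ be the integer whose binary digits are the bits of $g_i$. Let $A_*$ be the integer formed by the length bits. Let $A_D$ be the integer formed by the bits of $g_D$, \emph{together with all the bits of $G_1$ and the length bits}. Then $0\le A_i<2^{w_iB}$ for every $i$, and the digits of $G_2$ determine all the bits. Let $A^j_i$, $A^j_*$ be the values of the digits when only the $j$-th bit equals $1$. Put
\[
W(\ph)=(h_4^-h_0)^{2m}.
\]

\begin{lemma}\label{controls}
For every integer $K\ge1$ there are polynomials $\beta_i(e)$ with $\beta_i(0)=1$, and a function $\Gamma(\ph,e)=\sum_{l\ge K}\Gamma_l(\ph)e^l$, with the following properties. The sum is finite, and the $\Gamma_l$ are vector valued trigonometric polynomials whose degree is bounded independently of $K$. For every $j$ and every $e\in\R$, the curve in $G$ driven by $W\Gamma(\cdot,e)\,d\ph$ on $I_j$ joins the identity to the point with coordinates $A^j_i\,\beta_i(e)\,e^{(K+1)w_i}$.
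\end{lemma}

\begin{proof}
We treat each factor $G(V)$ separately. The products of $W$ with trigonometric polynomials form a dense subspace $\mathcal F$ of $L^2(4\pi/5,6\pi/5)$. So there is a curve $\mathsf p$ in $U$, with the components of $\dot{\mathsf p}$ in $\mathcal F$, that vanishes at the end-points of all the $I_j$ and such that the functions $q_\alpha(\mathsf p)$ are linearly independent on each $I_j$. There are also $f_j,f_{j\alpha}\in\mathcal F$ with
\[
\int_{I_l}f_j=\delta_{jl},\qquad\int_{I_l}q_{\alpha'}(\mathsf p)f_{j\alpha}=\delta_{jl}\delta_{\alpha\alpha'}.
\]
These choices do not depend on $K$.

Take $\beta_i=1$ for the coordinates $v$, and let $v^j(e)$ be their required values on $I_j$. Use the controls $e^K\dot{\mathsf p}+\sum_jv^j(e)f_j$ for $\eta^v$ and $\sum\mathsf x_{j\alpha}f_{j\alpha}$ for $\eta^0$. On $I_l$ we have $v=e^K(\mathsf p+O(e))$, and the final value of $v$ is $v^l(e)$. The final value of $Z(q_\alpha)$ is $e^{K\deg q_\alpha}(\mathsf M(e)\mathsf x)_{l\alpha}$, where $\mathsf M$ is a polynomial matrix with $\mathsf M(0)=\mathrm{Id}$. Take $\beta_i=\det\mathsf M$ for the coordinates $Z(q_\alpha)$. Their weights are at least $\deg q_\alpha+1$, so Cramer's rule gives a polynomial solution $\mathsf x(e)$ divisible by $e^K$.
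\end{proof}

The integer $K$ will be fixed in Section \ref{DIST}. The number $\lambda$ is then defined by
\[
\lambda^{M(K+1)}=\Lambda .
\]
Put $e_k=n_k^{-M}$ and $\ep_k=e_k^{K+1}$, so that $\ep_k\asymp\Lambda^{-k}$ and $\ep_k/\ep_{k+1}\to\Lambda$. Let $k_0$ be so large that, for $k\ge k_0$, both $\Lambda\ep_{k+1}/\ep_k$ and $\beta_i(e_k)$ belong to $[0.9,1.1]$.

A \emph{string} $\vs=(\vs_{kj})_{k\ge k_0,\,j\le2L}$ assigns a bit to each writing interval, from stage $k_0$ on. Let $A_{ki}$ and $A_{k*}$ be its digits in stage $k$. Let $\eta_\vs$ be the form on the $\ph$-line equal to $\vs_{kj}W\Gamma(\cdot,e_k)\,d\ph$ on $2\pi k+I_j$, and to $0$ elsewhere. The \emph{ideal curve} of $\vs$ is the curve driven by $\eta_\vs$ from the identity. Its limit as $\ph\to\infty$ is denoted by $g(\vs)=(g^1(\vs),g^2(\vs))$.

Recall the order of the bits, and notice that the direction of $g_D$ is central. It follows that stage $k$ multiplies the ideal curve by the element with coordinates $A_{ki}\beta_i(e_k)\ep_k^{w_i}$. Therefore
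\begin{equation}\label{triang}
g_i(\vs)=\sum_kA_{ki}\beta_i(e_k)\ep_k^{w_i}+(\text{a function of earlier digits}),
\end{equation}
where the earlier digits are the $A_{ki'}$, $i'<i$, of the same factor of $G$. The ranges of the digits and of the ratios $\ep_{k+1}/\ep_k$ give the following separation property.
\begin{itemize}
\item[(S)] If two sequences $(A_{ki})_k$ first differ at $k$, then the corresponding sums in \eqref{triang} differ by at least $\ep_k^{w_i}/2$.
\end{itemize}

\begin{lemma}\label{decode}
If $\vs$ and $\vs'$ first differ in stage $k$, then $|g^1(\vs)-g^1(\vs')|\lesssim\ep_k^6$, and the Carnot-Carath\'eodory distance between $g^2(\vs)$ and $g^2(\vs')$ is $\gtrsim\ep_k$.
\end{lemma}

\begin{proof}
The first estimate is clear from the size of the factors. For the second one, cancel the common initial factors and dilate by $1/\ep_k$. The two resulting points of $G_2$ depend continuously on the bits, on the ratios $\ep_{k'+1}/\ep_{k'}$ and on the numbers $\beta_i(e_{k'})$, $k'\ge k$. These data range in a compact set. For all such data the two points are distinct: apply (S) to the first coordinate of $G_2$ whose digits differ.
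\end{proof}

We also choose a real trigonometric polynomial $f$, independent of $K$, such that
\begin{equation}\label{choicef}
\sum_{j=1}^{2L}\Big|A_*^j-\int_{I_j}\Big(\frac{d}{d\ph}\big(\Lambda^{-2\ph/\pi}fh_0^3\big)\Big)^2d\ph\Big|<\frac1{20}.
\end{equation}
To find it, solve the equations exactly with a smooth function, and approximate this function in $C^1$.

\section{Construction of the distribution}\label{DIST}

\subsection{Polynomial approximation to order $m$}
Let $t\in[-1/2,0)$ and let $\kappa\ge0$ be small. We say that $(\sigma,y)$ is \emph{$\kappa$-close at time $t$} if
\[
|\sigma-\sigma_*(t)|+|\hat y-y_*(t)|\le\kappa|t|^{M+1}.
\]
For such a point, put $r=\re y_\rho$, $\sfe=\re y_\iota$ and $\tilde\Xi=y_\Xi/\sigma$. Let $\psi$ be the argument of $x$ nearest to $\ph(t)$. Let $\log\tilde\Xi$ be the logarithm nearest to $\log\Xi(t)$, and define
\[
\vartheta=\frac1{2\pi}\im\int_0^{\log\tilde\Xi}(1-e^z)^m\,dz .
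\]
Then $|\vartheta|\lesssim1/|t|$. We have $\psi=\ph(t')$ for some $t'$ with $|t'-t|\lesssim\kappa t^2$, so $\log\tilde\Xi=\log\Xi(t')+O(\kappa)$. The integral from $0$ to $2\pi i\,n_k$ equals $2\pi i\,n_k$, and the integrand vanishes to order $m$ on $2\pi i\Z$. Hence \eqref{winding} and \eqref{iota} give
\begin{equation}\label{count}
\begin{aligned}
&\vartheta=O(\kappa^m)&&\text{if }h_2(\psi)\ge0,\\
&\vartheta=n_k+O(\kappa^m),\quad n_k^M\sfe=1+O(\kappa)&&\text{if $\psi$ is in a writing interval of stage $k$.}
\end{aligned}
\end{equation}

We call a bounded function $F$ of such points \emph{admissible} if $F=[F]+O(\kappa^m)$, where $[F]$ is a polynomial in $\sigma^{\pm1},y,\bar y$ whose pole in $\sigma$ has order bounded independently of $K$ and $\lambda$. Admissible functions form an algebra, which contains the $y_b/\sigma$.

\begin{lemma}\label{admiss}
The following functions are admissible:
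\[
e^{\pm i\psi},\quad\frac{\sigma^2}{|x|^2},\quad\frac\sigma r,\quad\frac1{\tilde\Xi},\quad h_j^\pm(\psi)^{2m},\quad h_0(\psi)^{2m}\,\mathbf 1_{\{\re y_\flat>0\}} .
\]
\end{lemma}

\begin{proof}
The quantities $|x|^2/\sigma^2$, $r\,y_{1/\rho}/\sigma^2$ and $\tilde\Xi\,y_{1/\Xi}/\sigma$ are $1+O(\kappa)$. So the first four cases follow from Taylor's formula at $1$ for $z^{-1/2}$ and $z^{-1}$.

Let $S$ be the polynomial of degree $2m-1$ with $S=O(z^m)$ at $0$ and $S=1+O((z-1)^m)$ at $1$. Then $h^{2m}S(z/h)$ is a polynomial in $(h,z)$. For bounded $h$, it is $O(\kappa^m)$ if $z=O(\kappa)$, and it is $h^{2m}+O(\kappa^m)$ if $z=h+O(\kappa)$. Apply this to $h=\pm h_j(\psi)$, $z=y_{h_j^\pm}/\sigma$, and to $h=h_0(\psi)$, $z=(h+\re y_\flat/\sigma)/2$.
\end{proof}

Choose polynomials $S_1,S_2$ in $\cos\psi$ with $S_1h_1^{2m}+S_2h_2^{2m}=1$. The function
\[
\chi=S_1\,h_1^-(\psi)^{2m}+S_2\,h_2^-(\psi)^{2m}
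\]
is admissible. It vanishes if $h_1(\psi)\ge0$, and it equals $1$ if $h_2(\psi)\le0$. We take $[F]$ real when $F$ is real. Let $[d\vartheta]$ be the form $\frac1{2\pi}\im\big((1-\tilde\Xi)^m[1/\tilde\Xi]\,d\tilde\Xi\big)$. It differs from $d\vartheta$ by $O(\kappa^m/\sigma)$.

To remove the poles we use
\[
\Omega_r=1-\big(1-\sigma r^{-2}\re y_{\rho^2}\big)^m,\qquad\Omega_\sfe=1-\big(1-\sigma\sfe^{-2}\re y_{\iota^2}\big)^m .
\]
Both are $1+O(\kappa^m)$. Moreover, $r^{2m}\Omega_r$ and $\sfe^{2m}\Omega_\sfe$ are polynomials divisible by $\sigma$.

We introduce real coordinates $Y_1,\dots,Y_m$ and set $Y_{m+1}=0$. Choose first $d_1$ and then $\fa\ge2m+2$, large and independent of $K$ and $\lambda$. With $\fa_j=\fa(m+1-j)$, the forms
\[
\Theta_j=\Omega_r^{d_1}\big(r^{\fa_j}[d\vartheta]+\fa_jr^{\fa-1}Y_{j+1}[\chi]\,dr\big),\qquad j=1,\dots,m,
\]
are polynomial and divisible by $r$. The coordinate $Y_1$ will be very close to $r^{\fa_1}\vartheta$.

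Let $\mathcal T_l$ be the Taylor polynomial of degree $m-1$ of $z^{-l}$ at $1$. Let $\alpha=\im(\bar x\,dx)=|x|^2d\psi$. Define $\eta=\Phi\,\alpha$, where
\[
\Phi=\frac{\Omega_\sfe^{d_2}}{\sigma^2}\sum_{l\ge K}\sfe^l\Big[\mathbf 1_{\{\re y_\flat>0\}}W(\psi)\Gamma_l(\psi)\frac{\sigma^2}{|x|^2}\Big]\,\mathcal T_l\Big(\sfe\big(Y_1\sigma^{-\fa_1}[\sigma/r]^{\fa_1}\big)^M\Big).
\]
By Lemmas \ref{controls} and \ref{admiss}, the poles in $\sigma$ have order bounded independently of $K$ and $\lambda$. We choose $d_2$ larger than this order. We then \emph{fix $K\ge 3m$} so large that the following conditions hold:
\begin{itemize}
\item $\Phi$ is a polynomial in $(\sigma,y,\bar y,Y_1)$ divisible by $\sfe^{3m}$;
\item $4K+1\ge\deg f$ and $\lambda<2$;
\item \eqref{choicef} remains true when the factor $\lambda^{\ph/2\pi}$ is inserted in the integrals.
\end{itemize}
The form $\eta$ has components $\eta_1=(\eta_1^v,\eta_1^0)$ and $\eta_2$, for the two factors of $G$.

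\subsection{The structure}
Let $Q=(Q_1,\dots,Q_J)$, $J=m+10$, collect the $Y_j$ and the real and imaginary parts of the $R_b$. Put
\[
\tau=t-1,\qquad\xi=t^M-\sigma,\qquad\zeta_*(t)=\zeta_0\prod_{l=0}^J(t-l/J)^{M^2},
\]
where $\zeta_0\in(0,1]$ is small. Let $f^{h}(x,\sigma)$ be the homogeneous polynomial of degree $\deg f$ with $f^h(e^{i\ph},1)=f(\ph)$, and let
\[
\mathcal U=\tfrac12\,\sigma^{4K+1-\deg f}f^h(x,\sigma)\,(\re y_{h_0})^2\,(\re y_\flat+\re y_{h_0}).
\]
Let $P(t,p,Q)$ be the vector of polynomials expressing the equations \eqref{eqs} and
\[
|\zeta|^2=\zeta_*(t)^2,\qquad p_0=0,\qquad u=\mathcal U .
\]
Let $\mathbf e_0\in\R^c$ be the unit vector of the coordinate $p_0$, and consider the $\R^c$-valued form
\[
\varpi=\tau\,d(p-\tau^M\mathbf e_0)-(M+2)(p-\tau^M\mathbf e_0)\,d\tau .
\]

\begin{defi}\label{structure}
On $\R^n=\R^{1+c}_{(t,p)}\times\R^J_Q\times G$ we consider the following triangular structure.
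\begin{itemize}
\item[a)] $dR_b=t^2dy_b-y_{\tilde b}\,dt$ and $dY_j=\Theta_j$, with the term $\xi^mt^j\re\zeta\,dt$ added to the right hand side of the equation for $Q_j$, $j=1,\dots,J$.
\item[b)] The component $(v,Z)$ in $G_1$ is driven by $(\eta_1^v+\xi^m\varpi,\ \eta_1^0+|P|^2dt)$.
\item[c)] The component in $G_2$ is driven by $\eta_2$.
\end{itemize}
The point $o$ is given by $t=-\lambda^{-k_0}$, $(\sigma,y,\zeta)=(\sigma_*,y_*,\zeta_*)(t)$, $p_0=u=0$, $Q=0$, and the identity of $G$.
\end{defi}

Three parameters remain free: $\zeta_0$, $k_0$, and a small number $\tau_0>0$ that appears below. From now on, implicit constants may depend on all the other choices. They do not depend on these three parameters, nor on the curves under consideration.

\subsection{Reading the bits}

\begin{prop}\label{flat}
Let $\gamma:[0,s_0]\to\R^n$, $s_0\le3$, be a horizontal curve from $o$, parametrized by arc-length, that reaches $\{t=0\}$ for the first time at $s_0$. Let $\Delta=(\sigma,\hat y)-(\sigma_*,y_*)(t)$. Assume that, for some small $\delta\ge0$,
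\[
\int_0^{s_0}|\Delta'|\,ds\le\delta,\qquad\int_0^{s_0}(t')^-ds\le\delta^2 .
\]
Then there is a string $\vs'$ such that:
\begin{itemize}
\item[i)] the curve in $G$ driven by $\eta$ along $\gamma$ stays within distance $O(\delta^m)$ of the ideal curve of $\vs'$, and ends at $g(\vs')+O(\delta^m)$;
\item[ii)] $\re y_\flat$ has the sign of $2\vs'_{kj}-1$ whenever $\ph(t)\in2\pi k+I_j$ and $t^{4M}h_0(\ph(t))>\sfC\delta$, for a suitable constant $\sfC$;
\item[iii)] if $\delta=0$, then $Y_j(s_0)=0$ for all $j$.
\end{itemize}
\end{prop}

\begin{proof}
We have $\sup|\Delta|\le\delta$. So $|\xi|\le\delta$, and the additional terms in Definition \ref{structure} a) are $O(\delta^m)\,ds$. Let $s_1$ be the first parameter at which $t^M\le\delta^{1/3}$. On $[0,s_1)$ the curve is $\kappa$-close at time $t$, with $\kappa=2\delta|t|^{-M-1}\lesssim\delta^{1/3}$. Notice that $\sigma^{2m}\kappa^m\lesssim\delta^m$.

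\smallskip
\emph{The counter.} Put $\mathsf D_j=Y_j-r^{\fa_j}\vartheta$ for $j=1,\dots,m+1$. For $j\le m$ we have $\mathsf D_j(0)=0$ and
\[
d\mathsf D_j=\fa_jr^{\fa-1}\big(\mathsf D_{j+1}\chi+r^{\fa_{j+1}}\vartheta(\chi-1)\big)dr+O(\delta^m)\,ds .
\]
Where $\chi\ne1$ we have $\vartheta=O(\kappa^m)$, by \eqref{count}. So the term containing $\chi-1$ is $O(\delta^m)\,ds$. Where $\chi\ne0$ we have $h_1^+(\ph(t))\lesssim\kappa|t|$. Then \eqref{rconst} gives $|\chi\,dr|\lesssim(\delta/|t|+|\Delta'|)\,ds$, and hence $\int r|\chi\,dr|\lesssim\delta$. The function $r\mathsf D_{m+1}=-r\vartheta$ is bounded. By downward induction, $\mathsf D_j=O(\delta^{m+1-j})$. In particular,
\[
Y_1=r^{\fa_1}\vartheta+O(\delta^m)\quad\text{on }[0,s_1).
\]
If $\delta=0$, then $Y_j=r^{\fa_j}\vartheta$ tends to $0$ as $t\to0$. This is iii).

\smallskip
\emph{The form $\eta$.} As $\Phi$ is a polynomial, replacing $Y_1$ by $r^{\fa_1}\vartheta$ changes it by $O(\delta^m)$. After this replacement, the argument of $\mathcal T_l$ is $\sfe\vartheta^M(1+O(\kappa^m))$, which is bounded. Where $W(\psi)\ne0$, the argument equals $n_k^M\sfe+O(\kappa^m)$ and $n_k^M\sfe=1+O(\kappa)$, by \eqref{count}. There we have $\sfe^l\mathcal T_l=e_k^l+O(\sigma^l\kappa^m)$. Since $K\ge3m$, we obtain on $[0,s_1)$
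\begin{equation}\label{etaideal}
\eta=\mathbf 1_{\{\re y_\flat>0\}}W(\psi)\Gamma(\psi,e_k)\,d\psi+O(\delta^m)\,ds,
\end{equation}
where $k$ is the stage containing $\psi$.

\smallskip
\emph{The bits.} In stage $k$ we have $\kappa\asymp\kappa_k=\delta\lambda^{k(M+1)}$. Call \emph{core} of $(k,j)$ the set of $s<s_1$ with $\ph(t)\in2\pi k+I_j$ and $h_0(\ph(t))>\sfC_1\kappa_k$, where $\sfC_1$ is a large constant. Between two parameters of the core, $t$ stays within $\delta^2$ of the interval spanned by its two values. The function $h_0$ is Lipschitz, and it is unimodal on $I_j$. So, between the two parameters, $h_0(\ph(t))>\sfC_1\kappa_k/2$ and $|\re y_\flat|\ge t^Mh_0-\delta>0$. Hence $\re y_\flat$ has constant sign on the core. We define $\vs'_{kj}$ by this sign, and put $\vs'_{kj}=0$ if the core is empty. Parameters as in ii) lie in a core, so ii) holds.

Outside the cores we have $W(\psi)=O(\kappa^{2m})$. Thus \eqref{etaideal} says that $\eta$ differs by $O(\delta^m)\,ds$ from the pull-back of $\eta_{\vs'}$ by $\psi$. The curve driven by this pull-back is the ideal curve evaluated at $\psi(s)$, whether or not $\psi$ is monotone. This proves i) on $[0,s_1)$. After $s_1$ we have $|y|\lesssim\delta^{1/3}$, so $\Phi=O(\delta^m)$. The remaining part of the ideal curve has length $O(\delta^{K/3})=O(\delta^m)$.
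\end{proof}

\subsection{The model curves}
Fix a string $\vs$, angles $\mathsf z\in(0,\pi)^J$, a vector $a\in(1,2)^c$, and $\tau_1\in(0,\tau_0)$. The \emph{model curve} with these data is the horizontal lift from $o$ of the following graph over $t\in[-\lambda^{-k_0},1+\tau_1]$.

\begin{itemize}
\item For $t\le0$: $(\sigma,y,\zeta)=(\sigma_*,y_*,\zeta_*)$, except that $y_\flat$ has the sign $-$ outside the writing intervals with $\vs_{kj}=1$. Moreover, $p_0=0$ and $u=\mathcal U$. So $u=t^{4M(K+1)}fh_0^3$ on the writing intervals with $\vs_{kj}=1$, and $u=0$ elsewhere.
\item For $(l-1)/J\le t\le l/J$, $l=1,\dots,J$: $\zeta=e^{i\mathsf z_l}\zeta_*(t)$, and the other components of $p$ vanish.
\item For $t\ge1$: $p=\tau^M\mathbf e_0+\tau^{M+2}a$.
\end{itemize}

On the first arc we have $\xi=0$ and $R=0$. By Proposition \ref{flat} with $\delta=0$, at $t=0$ we have $Q=0$, and the component in $G$ is $g(\vs)$. Furthermore,
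\begin{equation}\label{vanish}
P=0\ \text{ for }t\le1,\qquad\alpha=0\ \text{ for }t\ge0,\qquad\varpi=0\ \text{ for }t\ge1 .
\end{equation}

\begin{lemma}\label{endpoints}
The end-point of the model curve is $\Psi(g(\vs),\mathsf z,a,\tau_1)$, where $\Psi$ is a local diffeomorphism from $G\times(0,\pi)^J\times(1,2)^c\times(0,\tau_0)$ to $\R^n$. Its length is $\ell_0+F(\vs)+\ell_1(a,\tau_1)$, where $\ell_0$ is a constant, and $\ell_1$ is smooth with $\ell_1(a,0)=0$ and $\partial\ell_1/\partial\tau_1\ge1$. If $k_0$ is large and $\zeta_0$ is small, then
\begin{equation}\label{Flength}
F(\vs)=\frac\omega2\sum_{k\ge k_0}(\lambda\Lambda^{-8})^k\,(A_{k*}+\mathsf o_k),\qquad|\mathsf o_k|\le\frac1{10},
\end{equation}
where $\mathsf o_k$ depends only on the bits of stage $k$.
\end{lemma}

\begin{proof}
The final value of $(t,p)$ is a diffeomorphic function of $(a,\tau_1)$. At $t=1$ we have
\[
Q_j=\sum_{l=1}^J\cos\mathsf z_l\int_{(l-1)/J}^{l/J}t^{Mm+j}\zeta_*(t)\,dt .
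\]
The matrix of these integrals is invertible, because a nonzero combination of $t,\dots,t^J$ has fewer than $J$ positive zeros. The third arc acts on $Q$ by a diffeomorphism depending on $(a,\tau_1)$. The last two arcs multiply $g(\vs)$ on the right by an element depending on $(\mathsf z,a,\tau_1)$. So the differential of $\Psi$ is block triangular and invertible.

The length does not depend on $\mathsf z$, and it depends on $\vs$ only through $u$. On the first arc, the slope of the graph tends to $0$ as $k_0\to\infty$. So a bit $\vs_{kj}=1$ adds to the length the amount $\frac12(1+o(1))\int\dot u^2dt$. We have $t^{4M(K+1)}=\Lambda^{-2\ph/\pi}$ and $\dot\ph=\omega\lambda^{\ph/2\pi}$. Hence \eqref{Flength} follows from \eqref{choicef} and the choice of $K$.
\end{proof}

\section{Minimality of the model curves}\label{MIN}

\begin{teo}\label{minimal}
If $\zeta_0$, $\tau_0$ and $1/k_0$ are small enough, then every model curve is length minimizing. Moreover, every length minimizer with the same end-points is strictly abnormal.
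\end{teo}

\begin{proof}
Fix a model curve, with string $\vs$. Let $p_*(t)$ be the folding of its projection, extended slightly beyond the end-points by the same formulas. It is of class $C^2$, and folding does not change the length of the model curve. Let $\gamma:[0,\ell]\to\R^n$ be a horizontal curve with the same end-points, parametrized by arc-length and not longer than the model curve. We apply Lemma \ref{calib} to $\hat\gamma=(t,\hat p)$, and keep the notation $\Delta$, $E$.

As the three parameters tend to $0$, so does $\ell-(t(\ell)-t(0))$, and hence $\int(t')^-ds$. Therefore $\dot p_*$ and $\ddot p_*$ tend to $0$ on the range of $t$, and $E$ tends to $0$, uniformly in $\gamma$. We shall prove that
\begin{equation}\label{goal}
E\lesssim E^{1.04},
\end{equation}
which forces $E=0$. We may assume that $E>0$. By \eqref{energy}, for some $\delta\asymp E^{1/2}$ we have
\[
\sup|\Delta|\le\int_0^\ell|\Delta'|\,ds\le\delta,\qquad\int_0^\ell(t')^-ds\le\delta^2 .
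\]
Let $s_0$ be the first parameter with $t=0$, and let $\vs'$ be given by Proposition \ref{flat}.

\medskip
\emph{Step 1. The strings agree at scales larger than $\delta$.}
By \eqref{vanish}, and since $t\ge-\delta^2$ after $s_0$,
\begin{equation}\label{alphasmall}
\int_{s_0}^\ell|\alpha|\lesssim\delta .
\end{equation}
So, after $s_0$, the component of $\gamma$ in $G_2$ is a horizontal curve of length $O(\delta)$. It goes from $g^2(\vs')+O(\delta^N)$ to $g^2(\vs)$. As $G_2$ has step $N$, the Carnot-Carath\'eodory distance between $g^2(\vs')$ and $g^2(\vs)$ is $O(\delta)$. By Lemma \ref{decode},
\begin{equation}\label{agree}
\ep_k\lesssim\delta\ \text{ for every stage $k$ where $\vs$ and $\vs'$ differ},\qquad|g^1(\vs)-g^1(\vs')|\lesssim\delta^6 .
\end{equation}

\medskip
\emph{Step 2. The equations $P=0$ almost hold.}
Let $(v,Z)$ be the component of $\gamma$ in $G_1$, and let $\bar v=v(\ell)$. Put $H=|v-\bar v|\,|P|$ and $\Pi=\int_0^\ell H^2ds$. We claim that
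\begin{equation}\label{penalty}
\Pi\lesssim E^3 .
\end{equation}
Consider $q=|\cdot-\bar v|^2\in V$. By \eqref{vanish}, along the model curve $q(v)|P|^2$ vanishes identically, and $\eta$ vanishes for $t\ge0$. So the final value of $Z(q)$ is its value at $g^1(\vs)$. Along $\gamma$, the same number equals
\[
\int_0^{s_0}q(v)\eta_1^0+\int_{s_0}^\ell q(v)\eta_1^0+\int_0^\ell H^2\,dt .
\]
Before $s_0$ we have $\xi^m=O(\delta^m)$. By Proposition \ref{flat}, the first integral is the value of $Z(q)$ at $g^1(\vs')$, up to $O(\delta^m)$.

In the second integral, $|\eta|\lesssim|y|^{3m}ds$, and $|y|$ is uniformly small. At each parameter, either $|y|\lesssim\delta$, or else $t>1$ and $|y|\lesssim\tau^M\lesssim|p_0|\le|P|$. So the second integral is at most $o(1)\Pi+O(\delta^m)$ in absolute value. With \eqref{agree}, we get $\int H^2dt\le o(1)\Pi+O(\delta^6)$.

Now $1\le2t'+48|\hat\gamma'-T|^2$. Hence
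\[
\Pi\lesssim E^3+o(1)\Pi+E\sup H^2 .
\]
The function $H$ is uniformly Lipschitz and $H(\ell)=0$. So $\sup H^3\lesssim\Pi$ by \eqref{spike}, and \eqref{penalty} follows.

We also need a lower bound for $|v-\bar v|$. On the second arc of the model curve, the $\mathbf e_0$-component of $\xi^m\varpi$ is $2t^{Mm}\tau^Mdt$. On the third arc it is $0$. Together with \eqref{alphasmall}, this gives, for $s\ge s_0$ and $t\le1$,
\[
\langle\bar v-v,\mathbf e_0\rangle=2\int_t^1\mathsf t^{Mm}(\mathsf t-1)^Md\mathsf t+O(\delta).
\]
Before $s_0$, the variation of $v$ is $o(1)$, by Proposition \ref{flat}. Thus
\begin{equation}\label{weight}
|v-\bar v|\gtrsim|\tau|^{M+1}\qquad\text{whenever $t\le1$ and $|\tau|^{M+1}\ge\sfC\delta$},
\end{equation}
for a suitable constant $\sfC$.

\medskip
It remains to estimate the right hand side of \eqref{gain}. Put $\mathsf f_i=|\dot p_{*i}|+|\ddot p_{*i}|$ and $\Theta=E^{0.55}$. We use the following criterion. Suppose that, on a set of parameters, there is a bounded function $\A\ge0$ with
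\begin{equation}\label{crit}
\mathsf f_i\lesssim\A^{0.99},\qquad\int_{\{\A\ge\sfC\Theta\}}\A\,|\Delta_i|\,ds\lesssim E^{1.45}.
\end{equation}
Then, on this set, $\int\mathsf f_i|\Delta_i|\,ds\lesssim\Theta^{-0.01}E^{1.45}+\Theta^{0.99}\delta\lesssim E^{1.04}$. For $t\le1$, the only coordinates with $\mathsf f_i\neq0$ are $\zeta$ and, when $t<0$, also $\sigma$, $y$ and $u$.

\medskip
\emph{Step 3. The coordinates $\sigma,y$, for $t<0$.}
Take $\A=|y_{*b}|$ for the roots, and $\A=\sigma_*$ for the other coordinates. The first condition in \eqref{crit} holds because $M=1000$. For a root, $|\Delta_b|$ is the smaller of the two numbers $|y_b\mp y_{*b}|$, up to a bounded factor. Hence
\begin{equation}\label{roots}
(|y_{*b}|+|\Delta_b|)\,|\Delta_b|\lesssim|y_b^2-y_{*b}^2| .
\end{equation}

Let $s_2$ be the first parameter at which $\sigma_*\le\Theta$ or $|\Delta_\sigma|+|\Delta_y|\ge\sigma_*/2$. We work on $[0,s_2]$. There, $\sigma\asymp\sigma_*$, $|y|\lesssim\sigma_*$, and $|t(s)|\le2|t(s')|$ for $s'\le s$. By \eqref{penalty} and \eqref{weight}, we have $\|P\|_{L^2}\lesssim E^{3/2}$.

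Define the \emph{error} of a root as $|y_b^2-y_{*b}^2|$, and the error of any other coordinate as $\sigma_*|\Delta_b|$. The error of $\sigma$ is $O(|P|)$. For the rules (P), (I) and (R), the equations \eqref{eqs} bound the error of $y_b$ pointwise by $|P|$ and by the errors of earlier coordinates. Here we use that $(\re y_b)^2$ and $(\im y_b)^2$ are Lipschitz functions of $y_b^2$.

Consider rule (D). Write $y_{\tilde b}=(b'(t)+Mt)y_b+\sigma_*b''(t)+\mathsf r$. By \eqref{eqs}, both $\sigma_*|\mathsf r|$ and $\sigma_*|R_b|$ are bounded by $|P|$ and by earlier errors. Definition \ref{structure} a) gives
\[
t^2d\Delta_b=(b'+Mt)\Delta_b\,dt+\mathsf r\,dt+dR_b+O(\delta^m)\,ds,\qquad\Delta_b(0)=R_b(0)=0 .
\]
The homogeneous equation is solved by $\sigma_*b_0$. We apply the variation of constants formula and integrate the term $dR_b$ by parts:
\[
\sigma_*|\Delta_b|(s)\lesssim|t(s)|^{-5}\Big(\sigma_*|R_b|(s)+\int_0^s\sigma_*(|R_b|+|\mathsf r|)\,ds'+\delta^m\Big).
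\]
Moreover, $|\Delta_{\tilde b}|\lesssim|\Delta_b|+|\mathsf r|$. So each of the five uses of (D) multiplies the bound on the $L^2$ norms of the errors by $O(\Theta^{-5/M})$. We conclude that all errors have $L^2$ norm $O(E^{3/2}\Theta^{-25/M})=O(E^{1.45})$.

By \eqref{roots} and the definition of $s_2$, the errors also dominate $|\Delta_\sigma|^2+|\Delta_y|^2$. So \eqref{spike}, with $q=4$, gives $|\Delta_\sigma|+|\Delta_y|\lesssim E^{0.58}=o(\Theta)$ on $[0,s_2]$. Hence $\sigma_*\le\Theta$ at $s_2$. It follows that $\sigma_*\lesssim\Theta$ at all later parameters with $t<0$. This proves \eqref{crit}.

\medskip
\emph{Step 4. The coordinates $u$ and $\zeta$, for $t\le1$.}
The function $\mathsf f_u$ vanishes unless $\ph(t)$ is in a writing interval with $\vs_{kj}=1$. On such an interval, $\mathsf f_u\lesssim\sigma_*h_0=|y_{*\flat}|$, and
\[
|\Delta_u|\lesssim|P|+|\Delta_\sigma|+|\Delta_x|+|\Delta_{h_0}|+|\Delta_\flat|+\sigma_*^{4K+4}h_0^3\,\mathbf 1_{\{\re y_\flat\le0\}} .
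\]
The first term contributes $O(E^{3/2})$ to $\int\mathsf f_u|\Delta_u|$. The next four contribute $O(E^{1.04})$, by Step 3. If the last term is not zero, then Proposition \ref{flat} ii) and \eqref{agree} show that either $\sigma_*^4h_0\lesssim\delta$ or $\sigma_*^{K+1}\asymp\ep_k\lesssim\delta$. In both cases this term is $O(\delta^3)$.

For $\zeta$ take $\A=\zeta_*$. Then $\mathsf f_\zeta\lesssim\A^{0.99}$ and $\A|\Delta_\zeta|\le|P|$. Where $\A\ge\Theta$ we have $|\tau|\gtrsim\Theta^{1/M^2}$, and hence $|P|\lesssim\Theta^{-2/M}H$ by \eqref{weight}. Now \eqref{crit} follows from \eqref{penalty}.

\medskip
\emph{Step 5. All coordinates, for $t>1$.}
Take $\A=\tau^M$, so that $\mathsf f_i\lesssim\A^{0.99}$. Let $\tilde\Delta=p-\tau^M\mathbf e_0-\tau^{M+2}a$ be the deviation before folding. Then $|\Delta|\le|\tilde\Delta|$ and $\tilde\Delta(\ell)=0$. If $\tau_1^M\le\Theta$, then $\A\lesssim\Theta$ and there is nothing to prove. Otherwise, let $s_3$ be the last parameter at which $\tau\le\Theta^{1/M}$ or $|\tilde\Delta|\ge\tau^M/2$. On $[s_3,\ell]$ we have $|P|\ge p_0\ge\tau^M/2$, $|p|\lesssim\tau^M$, and $\tau(s)\le2\tau(s')$ for $s\le s'$.

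Observe that $\varpi=\tau^{M+3}d(\tilde\Delta/\tau^{M+2})$ and $\alpha=\im(\bar x\,\varpi_x)/\tau$. Therefore $dv=\mathsf B\varpi$, for a matrix $\mathsf B=\xi^m\mathrm{Id}+O(\tau^M)$. This matrix is close to the identity and is uniformly Lipschitz along $\gamma$. We integrate the identity
\[
d(\tilde\Delta/\tau^{M+2})=\tau^{-M-3}\,\mathsf B^{-1}d(v-\bar v)
\]
by parts between $s$ and $\ell$, and we use $\tau^M|v-\bar v|\le2H$. The result is
\[
\tau^M|\tilde\Delta|(s)\lesssim\Theta^{-2/M}\Big(H(s)+\int_s^\ell H\,ds'\Big).
\]
By \eqref{penalty}, $\tau^M|\tilde\Delta|$ has norm $O(E^{1.45})$ in $L^2(s_3,\ell)$. As in Step 3, \eqref{spike} gives $|\tilde\Delta|\lesssim E^{0.58}=o(\Theta)$ on $[s_3,\ell]$. Hence $\tau\le\Theta^{1/M}$ at $s_3$, and $\A\lesssim\Theta$ at all earlier parameters with $t>1$. This proves \eqref{crit}, and completes the proof of \eqref{goal}.

\medskip
Thus $E=0$. Then $\hat\gamma'=T(t)$, so $\hat\gamma$ is the arc-length parametrization of the graph of $p_*$. In particular, $\gamma$ has the same length as the model curve, which is therefore minimizing. Along $\gamma$, the coordinate $\sigma$ vanishes on an interval but not identically. Normal extremals of an analytic structure are analytic, so $\gamma$ is not normal. By Pontryagin Maximum Principle, it is strictly abnormal.
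\end{proof}

\section{Dimension of spheres and applications}

\begin{lemma}\label{dimension}
The set $\mathcal K=\{(g(\vs),F(\vs))\}\subset\R^{D+1}$, where $\vs$ ranges over all strings, satisfies
\[
\dim_H\mathcal K\ge\frac B{B+2}\Big(D+1-\frac{12c+20}N\Big).
\]
\end{lemma}

\begin{proof}
Choose all bits independently and uniformly. We bound the probability that $(g,F)$ lies in a given ball of small radius $\mathsf h$. In this proof constants may depend on $k_0$. We reveal the bits of all stages in groups: first those belonging to $g_1$, then those belonging to $g_2$, and so on up to $g_D$, and finally the length bits.

Suppose that the groups before $g_i$ are known. By \eqref{triang} and (S), membership in the ball leaves at most one possibility for the digits $A_{ki}$ with $\ep_k^{w_i}>4\mathsf h$. This includes the case $i=D$, because (S) holds for arbitrary sequences of digits. The number of these stages is $\log_2(1/\mathsf h)/(w_i(B+2))+O(1)$. So the conditional probability is $\lesssim\mathsf h^{B/(B+2)}$ for $i<D$. For $i=D$, it is $\lesssim\mathsf h^{(1-(12c+20)/N)B/(B+2)}$.

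Once all the other bits are known, \eqref{Flength} shows in the same way that the digits $A_{k*}$ are determined as long as $\Lambda^{-8k}\ge\sfC\mathsf h$. This has probability $\lesssim\mathsf h^{B/(B+2)}$. We multiply these bounds and apply the mass distribution principle \cite[Chapter 4]{Falc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\ep<1$. The number $c$ is absolute. So we can choose first $N$, and then $B$, in such a way that the bound of Lemma \ref{dimension} exceeds $D+1-\ep$. We choose $\zeta_0$, $\tau_0$ and $k_0$ as required in Lemma \ref{endpoints} and Theorem \ref{minimal}, with $k_0$ so large that $0\le F<\tau_0/2$.

Let $\mathcal I=(\ell_0+\tau_0/2,\ \ell_0+\tau_0)$ and $\varrho\in\mathcal I$. For $a\in(1,2)^c$ and $F$ in a neighborhood of the range of $F(\vs)$, the equation $\ell_0+F+\ell_1(a,\tau_1)=\varrho$ has a unique solution $\tau_1(a,F)\in(0,\tau_0)$. This solution is smooth and $\partial\tau_1/\partial F\ne0$. By Lemma \ref{endpoints}, the map
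\[
(g,F,\mathsf z,a)\mapsto\Psi\big(g,\mathsf z,a,\tau_1(a,F)\big)
\]
is a local diffeomorphism. Let $\Sigma_\varrho$ be the image of $\mathcal K\times(0,\pi)^J\times(1,2)^c$. Then
\[
\dim_H\Sigma_\varrho\ge\dim_H\mathcal K+J+c>D+1+J+c-\ep=n-\ep .
\]
The points of $\Sigma_\varrho$ are end-points of model curves of length $\varrho$. So ii) and iii) follow from Theorem \ref{minimal}, and i) follows from Lemma \ref{orbit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{carnot}]
Let $\mathbb F$ be the group of Lemma \ref{orbit}, acting on the right, and let $\mathbb H$ be the stabilizer of $o$. It is closed, and it is connected because $\R^n$ is simply connected. The orbit map $\pi:\mathbb F\to\R^n$ is a submersion. It sends horizontal curves to horizontal curves with the same controls. Conversely, a horizontal curve from $o$ to $\pi(g)$ lifts to a horizontal curve from $\mathbb H$ to $g$. Hence the distance of $g$ from $\mathbb H$ is $d(o,\pi(g))$. The level set of height $\varrho\in\mathcal I$ contains $\pi^{-1}(\Sigma_\varrho)$, whose dimension is larger than $\dim\mathbb F-\ep$.
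\end{proof}

\begin{remark}\label{sharp}
In a complete structure of step at most $\mathsf s$, the function $d(o,\cdot)$ is locally H\"older continuous with exponent $1/\mathsf s$. Cover a ball by $O(\mathsf h^{-n})$ cubes of side $\mathsf h$. Each cube meets only spheres whose radii lie in an interval of length $O(\mathsf h^{1/\mathsf s})$. By Fatou's lemma, almost every sphere has dimension at most $n-1/\mathsf s$. So Theorem \ref{main} cannot hold with $\dim_H\Sigma_\varrho=n$, and the step of the examples must tend to infinity as $\ep\to0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Asmooth} {\sc A. Agrachev}, {\em Any sub-Riemannian metric has points of smoothness}. Dokl. Math. 79 (2009); arXiv:0808.4059.

\bibitem{Aopen} {\sc A. Agrachev}, {\em Some open problems}. In: Geometric Control Theory and Sub-Riemannian Geometry, Springer INdAM Ser. 5 (2014), 1--13.

\bibitem{ABCK} {\sc A. Agrachev, B. Bonnard, M. Chyba \& I. Kupka}, {\em Sub-Riemannian sphere in Martinet flat case}. ESAIM Control Optim. Calc. Var. 2 (1997), 377--448.

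\bibitem{AS} {\sc A. Agrachev \& A. Sarychev}, {\em Sub-Riemannian metrics: minimality of abnormal geodesics versus subanalyticity}. ESAIM Control Optim. Calc. Var. 4 (1999), 377--403.

\bibitem{Balogh} {\sc Z. M. Balogh}, {\em Size of characteristic sets and functions with prescribed gradient}. J. Reine Angew. Math. 564 (2003), 63--83.

\bibitem{BFPR} {\sc A. Belotto da Silva, A. Figalli, A. Parusi\'nski \& L. Rifford}, {\em Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3}. Invent. Math. 229 (2022), 395--448.

\bibitem{BLD} {\sc E. Breuillard \& E. Le Donne}, {\em On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry}. Proc. Natl. Acad. Sci. USA 110 (2013). Numbering as in arXiv:1204.1613.

\bibitem{CJ} {\sc Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli, M. Sigalotti \& A. Socionovo}, {\em Not all sub-Riemannian minimizing geodesics are smooth}. arXiv:2501.18920.

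\bibitem{CG} {\sc L. Corwin \& F. P. Greenleaf}, {\em Representations of nilpotent Lie groups and their applications, Part I}. Cambridge University Press, 1990.

\bibitem{Falc} {\sc K. Falconer}, {\em Fractal geometry}. Wiley, 1990.

\bibitem{Kupka} {\sc I. Kupka}, {\em Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds}. Proc. Amer. Math. Soc. 16 (1965), 954--957.

\bibitem{LD} {\sc E. Le Donne}, {\em Metric Lie groups. Carnot-Carath\'eodory spaces from the homogeneous viewpoint}. arXiv:2410.07291.

\bibitem{LLMV} {\sc E. Le Donne, G. P. Leonardi, R. Monti \& D. Vittone}, {\em Extremal curves in nilpotent Lie groups}. Geom. Funct. Anal. 23 (2013), 1371--1401.

\bibitem{LLNPR} {\sc E. Le Donne, A. Lerario, L. Nalon, N. Paddeu \& L. Rizzi}, {\em Sard property for rank 2 polarizations in metabelian Lie groups}. arXiv:2607.12530.

\bibitem{LMOPV} {\sc E. Le Donne, R. Montgomery, A. Ottazzi, P. Pansu \& D. Vittone}, {\em Sard property for the endpoint map on some Carnot groups}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1639--1666.

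\bibitem{LN} {\sc E. Le Donne \& L. Nalon}, {\em Euclidean rectifiability of sub-Finsler spheres in free-Carnot groups of step 2}. arXiv:2403.10196.

\bibitem{LNG} {\sc E. Le Donne \& S. Nicolussi Golo}, {\em Regularity properties of spheres in homogeneous groups}. Trans. Amer. Math. Soc. 370 (2018), 2057--2084.

\bibitem{LRT} {\sc A. Lerario, L. Rizzi \& D. Tiberio}, {\em A sub-Riemannian endpoint map with no regular values}. arXiv:2609.05991.

\bibitem{LS} {\sc W. Liu \& H. J. Sussmann}, {\em Shortest paths for sub-Riemannian metrics on rank-two distributions}. Mem. Amer. Math. Soc. 118 (1995), no. 564.

\bibitem{Mont} {\sc R. Montgomery}, {\em A tour of subriemannian geometries, their geodesics and applications}. AMS, 2002.

\bibitem{Pol} {\sc A. D. Pollington}, {\em On the density of sequence $\{n_k\xi\}$}. Illinois J. Math. 23 (1979), 511--515.

\bibitem{Rif} {\sc L. Rifford}, {\em Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry}. J. \'Ec. polytech. Math. 10 (2023), 1195--1244.

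\bibitem{RT} {\sc L. Rifford \& E. Tr\'elat}, {\em Morse--Sard type results in sub-Riemannian geometry}. Math. Ann. 332 (2005), 145--159.

\bibitem{RSS} {\sc T. Rossi, A. J. A. Schiavoni Piazza \& A. Socionovo}, {\em Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds}. arXiv:2603.23068.

\bibitem{WZ} {\sc B. Wang \& I. Zelenko}, {\em An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps}. arXiv:2610.24080.

\end{thebibliography}
\end{document}
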